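\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{obs}[thm]{Observation}
\newtheorem{clm}[thm]{Claim}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title[Recoloring below the maximum degree]{Recoloring graphs with fewer colors\\ than the maximum degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper gives sufficient conditions for all the $k$-colorings of a graph to be connected by Kempe changes when $k$ is smaller than the maximum degree $\Delta$. Reed proved that for some $\varepsilon>0$, every graph of clique number $\omega$ has a $k$-coloring as soon as $k\ge(1-\varepsilon)(\Delta+1)+\varepsilon\omega$. We prove the recoloring version of this theorem: under the same condition, all $k$-colorings are Kempe equivalent. One can take $\varepsilon=1/324$ for all graphs, and $\varepsilon=1/16-o(1)$ as $\Delta-\omega\to\infty$. It was known that $\varepsilon$ cannot exceed $1/3$, but as far as we know no positive value had been established.

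Our other results give the constant $1/4-o(1)$ when $\omega=o(\Delta)$, and also when $\omega$ is replaced by the chromatic number. All of them come from a deterministic procedure that removes one color from an arbitrary coloring by Kempe changes, unless the graph contains a large clique.
\end{abstract}
\maketitle

\section{Introduction}

A \emph{Kempe change} in a properly colored graph exchanges two colors on one connected component of the subgraph that they induce. This is a basic tool for modifying a coloring. It is also the transition rule of the Wang--Swendsen--Koteck\'y algorithm for sampling colorings~\cite{WSK89}, which can only be correct if any two $k$-colorings are joined by a sequence of Kempe changes. A graph with this property is called \emph{$k$-recolorable} (see~\cite{Moh07} for background). Las Vergnas and Meyniel~\cite{LM81} proved that graphs of maximum degree $\Delta$ are $k$-recolorable for all $k\ge\Delta+1$. Mohar~\cite{Moh07} conjectured an analogue of Brooks' theorem, and it was proved in~\cite{FJP17,BBFJ19} that for $\Delta\ge3$, the triangular prism is the only connected graph with two inequivalent $\Delta$-colorings.

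What happens below $\Delta$? If we only ask for the existence of a coloring, then the number of colors that can be saved is proportional to the gap between $\Delta+1$ and the clique number.

\begin{thm}[\cite{Ree98}]\label{thm:reed}
There is $\varepsilon>0$ such that every graph of maximum degree $\Delta$ and clique number $\omega$ is $k$-colorable for all integers $k\ge(1-\varepsilon)(\Delta+1)+\varepsilon\omega$.
\end{thm}

Reed conjectured that $\varepsilon=1/2$ works. For large $\Delta$, the values $1/26$, $1/13$ and $0.119$ were obtained in~\cite{BPP22}, \cite{DP17} and~\cite{HJK22}. Bamas and Esperet~\cite{BE19} gave a distributed version for gaps $\Omega(\log\Delta)$, in which the algorithm returns either a coloring or a large clique.

De Meyer, Legrand-Duchesne, Le\'on, Planken and Tamitegama~\cite{DLLPT25} studied the largest $\varepsilon$ for which ``$k$-colorable'' can be replaced by ``$k$-recolorable'' in Theorem~\ref{thm:reed}. A construction from~\cite{BHLN24} shows that $\varepsilon\le1/3$. It uses \emph{frozen} colorings, in which Kempe changes can only rename the color classes. It is proved in~\cite{DLLPT25} that frozen colorings cannot give a better upper bound, and it is conjectured there that $\varepsilon=1/3$. Lower bounds are known in special classes, such as odd-hole-free graphs~\cite{DLLPT25}. For general graphs, to our knowledge, it was open whether any $\varepsilon>0$ works. Our main result settles this question.

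\begin{thm}\label{thm:main}
Let $G$ be a graph of maximum degree $\Delta$ and clique number $\omega$, and let $g=\Delta+1-\omega$. Then $G$ is $k$-recolorable for every integer $k$ such that
\[
k\ge\Delta+1-\frac{g}{324}\qquad\text{or}\qquad k\ge\Delta+1-\frac g{16}+2\sqrt g .
\]
\end{thm}

There is no assumption on $\Delta$ or on $g$. We do not reach the conjectured constant $1/3$, but we come closer to it in Theorems~\ref{thm:chi} and~\ref{thm:small} below.

Our proof has a parallel in the alternative used in~\cite{BE19}, following~\cite{Ree98,MR14}. Non-adjacent vertices in a neighborhood can be used to repeat a color there, and a repeated color leaves room for the central vertex. If there are not enough such vertices, we find a clique. In~\cite{BE19} the repetitions are produced in an uncolored graph, by a random coloring in the sparse part and by an antimatching in the dense parts. Here we are handed a coloring and may not erase it. We show that the same alternative holds when each repetition has to be produced by Kempe changes. For $x\ge0$, let
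\[
s(x)=\tfrac14\left(x-6\sqrt x\right).
\]

\begin{thm}\label{thm:elim}
Let $G$ be a graph of maximum degree at most $\Delta$ and clique number at most $\Delta+1-g$, where $g\ge0$, and let $K\ge\Delta+1-s(g)$ be an integer. Then $G$ is $K$-colorable. Moreover, any prescribed color can be removed from any $(K+1)$-coloring of $G$ by a sequence of Kempe changes.
\end{thm}

The first assertion is Theorem~\ref{thm:reed} with $\varepsilon=1/4-o(1)$ as $g\to\infty$. This is larger than the constants quoted above, and the proof uses no probability. Repeated use of the second assertion gives the following two results.

\begin{thm}\label{thm:chi}
Let $G$ be a graph of maximum degree at most $\Delta$ and chromatic number at most $\Delta+1-\gamma$, where $\gamma\ge0$. Then $G$ is $k$-recolorable for all integers $k\ge\Delta+2-s(\gamma)$.
\end{thm}

\begin{thm}\label{thm:small}
For every $\eta>0$ there is $\delta>0$ such that every graph of maximum degree $\Delta$ and clique number at most $\delta\Delta$ is $k$-recolorable for all integers $k\ge(\frac34+\eta)\Delta$.
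\end{thm}

Theorem~\ref{thm:small} applies in particular to $K_r$-free graphs of large maximum degree. The constant $3/4$ cannot be replaced by a number less than $2/3$.

\medskip

Section~\ref{sec:prel} contains the definitions and the two earlier results that we use. Theorem~\ref{thm:elim} is proved in Section~\ref{sec:clique}, and the other theorems are deduced from it in Section~\ref{sec:rec}. Section~\ref{sec:conc} contains some remarks and open questions.

\section{Preliminaries}\label{sec:prel}

\subsection{Kempe changes}

Graphs are finite, simple and non-empty. A \emph{$k$-coloring} is a proper vertex coloring with colors from a fixed set of size $k$; it need not use all of them. Two $k$-colorings are \emph{Kempe equivalent} if a sequence of Kempe changes within this set of colors turns one into the other. Kempe changes are reversible, so this is an equivalence relation.

We use only two kinds of Kempe changes. The first gives a vertex a color that does not appear in its neighborhood. The second exchanges the colors of two adjacent vertices $u,v$, when $v$ is the only neighbor of $u$ with the color of $v$, and $u$ is the only neighbor of $v$ with the color of $u$.

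\begin{obs}\label{obs:lift}
Let $W$ be the union of some color classes in a coloring of $G$. A Kempe change in $G-W$ between two colors that are not used on $W$ is also a Kempe change in $G$.
\end{obs}

The next result is only needed to cover the case $k\ge\Delta+1$.

\begin{thm}[\cite{LM81}]\label{thm:lm}
A graph of maximum degree $\Delta$ is $k$-recolorable for every $k\ge\Delta+1$.
\end{thm}

\subsection{Vertex partitions}

The following theorem of Lov\'asz is only used for Theorem~\ref{thm:small}.

\begin{thm}[\cite{Lov66}]\label{thm:lov}
Let $a,b\ge0$ be integers. The vertex set of a graph of maximum degree at most $a+b+1$ can be partitioned into two sets, inducing subgraphs of maximum degree at most $a$ and at most $b$, respectively.
\end{thm}

\section{Graphs with small clique number}\label{sec:clique}

The goal of this section is Theorem~\ref{thm:elim}. It reduces to the following statement about a single uncolored vertex.

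\begin{lem}\label{lem:ext}
Let $H$ be an $n$-vertex graph of maximum degree at most $\Delta$ and clique number at most $\Delta+1-g$, where $g\ge 0$, and let $K\ge\Delta+1-s(g)$ be an integer. Let $r$ be a vertex of $H$ and let $\varphi$ be a $K$-coloring of $H-r$. Then at most $n$ Kempe changes in $H-r$ turn $\varphi$ into a $K$-coloring in which some color does not appear in $N(r)$.
\end{lem}

We first deduce the theorem, and prove the lemma in the rest of the section.

\begin{proof}[Proof of Theorem~\ref{thm:elim}]
Every induced subgraph of $G$ satisfies the hypotheses of Lemma~\ref{lem:ext}. So we can color $G$ with $K$ colors by adding its vertices one at a time.

Now consider a $(K+1)$-coloring of $G$, and let $U$ be the class of the prescribed color. If $U$ is non-empty, choose $r\in U$ and apply Lemma~\ref{lem:ext} to $H=G-(U\setminus\{r\})$ with the other $K$ colors. By Observation~\ref{obs:lift}, the resulting changes are Kempe changes in $G$. As $U$ is stable, $r$ has the same neighbors in $H$ and in $G$, so we can then give $r$ one of the other $K$ colors. This decreases $|U|$ by one, and we repeat until $U$ is empty.
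\end{proof}

The idea behind Lemma~\ref{lem:ext} is as follows. If $r$ cannot be colored, then it sees every color, and most of its neighbors are the only ones with their color. These neighbors must also see every color other than their own, and so on. In the set of vertices reached in this way, a count shows that for many edges the colors of the two ends can be exchanged. If $uv$ and $uw$ are two such edges and $v,w$ are non-adjacent, then the exchange on $uv$ repeats a color in $N(w)$ and makes another color available for $w$. Otherwise we get a large clique.

The difficulty is that the recolorings along a long path from $w$ back to $r$ can interfere with each other. We control this by reaching all the vertices from a tree that is small compared to its neighborhood.

\medskip

Assume for a contradiction that the lemma fails for $H$, $r$ and $\varphi$. Then $K\le\Delta$. Let $D=2(\Delta+1-K)\ge2$. The hypothesis on $K$ reads
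\begin{equation}\label{eq:gap}
g\ge 2D+6\sqrt g .
\end{equation}
In particular $g>36$. Since the clique number is at least $1$, we also have $g\le\Delta$.

\subsection{Routes}

We write $x\to y$ if $y\ne r$ is a neighbor of $x$ and no other neighbor of $x$ has color $\varphi(y)$. Consider a sequence $P=(x_0,\dots,x_\ell)$ of distinct vertices such that $x_0=r$ and $x_i\to x_{i+1}$ for all $i<\ell$. For $i<\ell$, we say that $x_i$ \emph{requests} the color $\varphi(x_{i+1})$. We call $P$ a \emph{route} if no two adjacent vertices of $P$ request the same color. This condition applies to all pairs that are adjacent in $H$, whether or not they are consecutive in $P$.

\begin{lem}\label{lem:route}
Let $P$ be a route ending at $x$, and let $a$ be a color that is not requested by any neighbor of $x$ on $P$.
\begin{itemize}
\item[(i)] Some neighbor of $x$ has color $a$.
\item[(ii)] Let $u,v$ be vertices outside $P$ with $\varphi(u)=a$ and $x\to u\to v\to u$. Assume that no neighbor of $u$ on $P$ requests $\varphi(v)$, and that no neighbor of $v$ on $P$ requests $a$. Then $x$ is adjacent to $v$.
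\end{itemize}
\end{lem}

\begin{proof}
Write $P=(x_0,\dots,x_\ell)$. Let $c_i$ be the request of $x_i$ for $i<\ell$, and let $c_\ell=a$. By assumption, $c_i\ne c_j$ whenever $x_i$ and $x_j$ are adjacent.

Suppose that (i) fails. For $i=\ell,\ell-1,\dots,1$ in turn, give $x_i$ the color $c_i$. We check that for each $0\le i\le\ell$, the color $c_i$ is absent from $N(x_i)$ once $x_\ell,\dots,x_{i+1}$ have been recolored. For $i=\ell$ this is our assumption. For $i<\ell$, the only neighbor of $x_i$ that originally had color $c_i$ is $x_{i+1}$, and every recolored neighbor $x_j$ of $x_i$, including $x_{i+1}$, now has a color $c_j\ne c_i$. So each step is a Kempe change, and after $\ell\le n-1$ changes the color $c_0$ is absent from $N(r)$. This is a contradiction.

Suppose that (ii) fails. Exchange the colors of $u$ and $v$, which is a Kempe change. The colors on $P$ are unchanged. Each relation $x_i\to x_{i+1}$ still holds, because neither $u$ nor $v$ takes a color requested by one of its neighbors on $P$. Thus $P$ is still a route, with the same requests. But $a$ is now absent from $N(x)$, and the argument for (i) gives a contradiction after at most $n$ changes in total.
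\end{proof}

\subsection{A tree with a large boundary}

A \emph{route tree} is a tree $T$ in $H$, rooted at $r$, in which every path starting at the root is a route. Its \emph{boundary} $\partial T$ is the set of vertices $x\notin T$ such that some path of $T$ starting at the root, followed by $x$, is a route. We write $|T|$ for the number of vertices of $T$. Let
\[
\theta=\frac{2\Delta}{\sqrt g},
\]
choose a route tree $T$ that maximizes $|\partial T|-\theta|T|$, and let $X=\partial T$.

All $K$ colors appear in $N(r)$, so at least $2K-\Delta>\Delta-D$ of them appear exactly once. By~\eqref{eq:gap} and $g\le\Delta$, we have $\Delta-D\ge\frac\Delta g(g-D)\ge\theta$. Comparing $T$ with the one-vertex tree therefore gives
\begin{equation}\label{eq:big}
|X|\ge\theta|T|>0 .
\end{equation}

A color $c$ is \emph{blocked} at a vertex $z$ if $z$ has a neighbor in $T$ that has a child of color $c$ in $T$. Let $\beta(z)$ be the number of colors blocked at $z$, and let
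\[
e(z)=2\beta(z)+|N(z)\cap T| .
\]
For a set $Z$ of vertices, write $e(Z)=\sum_{z\in Z}e(z)$. Each edge of $T$ blocks one color at no more than $\Delta$ vertices, and each vertex of $T$ has at most $\Delta$ neighbors. Together with~\eqref{eq:big}, this gives
\begin{equation}\label{eq:err}
e(V(H))\le3\Delta|T|\le\tfrac32\sqrt g\,|X| .
\end{equation}

For $z\notin T$, define
\[
N^+(z)=\{y\notin T: z\to y\text{ and $\varphi(y)$ is not blocked at $z$}\}.
\]
The vertices of $N^+(z)$ have distinct colors. Let $Y$ be the set of vertices outside $X$ that belong to $N^+(x)$ for some $x\in X$.

For each $x\in X$, fix a route $P_x$ consisting of a path of $T$ followed by $x$. Every request on $P_x$ comes from an edge of $T$, except for the last one, which is $\varphi(x)$. We will use the following two facts.

\begin{itemize}
\item[(R1)] If $x\in X$ and $y\in N^+(x)$, then $P_x$ followed by $y$ is a route. Indeed, $y$ is not on $P_x$, and the new request $\varphi(y)$ is neither blocked at $x$ nor equal to $\varphi(x)$.
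\item[(R2)] If in addition $z\in N^+(y)\setminus X$, then $P_x$ followed by $y,z$ is a route. Indeed, $z$ is a new vertex, and $\varphi(z)$ is neither blocked at $y$ nor equal to $\varphi(y)$. It also differs from $\varphi(x)$, since $y\to z$ and $x$ is another neighbor of $y$.
\end{itemize}

\begin{clm}\label{clm:out}
For every $z\in X\cup Y$ we have $|N^+(z)|\ge\Delta-D-e(z)$.
\end{clm}

\begin{proof}
Let $c\ne\varphi(z)$ be a color that is not blocked at $z$. We show that $c$ appears in $N(z)$. If $z\in X$, this is Lemma~\ref{lem:route}(i) for $P_z$. If $z\in Y$, choose $x\in X$ with $z\in N^+(x)$. Either $c=\varphi(x)$, or Lemma~\ref{lem:route}(i) applies to $P_x$ followed by $z$.

There are at least $K-1-\beta(z)$ such colors $c$, and $z$ has at most $\Delta$ neighbors. So at least
\[
2(K-1-\beta(z))-\Delta=\Delta-D-2\beta(z)
\]
of these colors appear exactly once in $N(z)$. At most $|N(z)\cap T|$ of the corresponding neighbors lie in $T$.
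\end{proof}

\begin{clm}\label{clm:closed}
We have $|N^+(x)\setminus X|\le\theta+1$ for every $x\in X$, and $|N^+(y)\setminus X|\le2\theta+1$ for every $y\in Y$.
\end{clm}

\begin{proof}
Let $x\in X$, and add $x$ to $T$ as the end of $P_x$. By (R1), the boundary of the new route tree contains $X\setminus\{x\}$ and $N^+(x)\setminus X$. The choice of $T$ gives $|N^+(x)\setminus X|-1-\theta\le0$.

Let $y\in Y$, and choose $x\in X$ with $y\in N^+(x)$. Add $x$ to $T$ as before, and add $y$ as a child of $x$. By (R1) this is a route tree, and by (R2) its boundary contains $X\setminus\{x\}$ and $N^+(y)\setminus X$. Hence $|N^+(y)\setminus X|-1-2\theta\le0$.
\end{proof}

\subsection{Finding a clique}

Two vertices $u,v\in X\cup Y$ are \emph{partners} if $v\in N^+(u)$ and $u\in N^+(v)$. A vertex is \emph{reliable} if it belongs to $X$, or if it belongs to $Y$ and has at least three partners in $X$.

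\begin{clm}\label{clm:clique}
Every $u\in X$ has at most $\Delta-g$ reliable partners.
\end{clm}

\begin{proof}
It is enough to show that any two reliable partners $v,w$ of $u$ are adjacent, since $u$ and its reliable partners then form a clique. The colors $a=\varphi(u)$, $b=\varphi(v)$ and $\varphi(w)$ are distinct.

If $w\in X$, let $P=P_w$. If $w\in Y$, then its partners have distinct colors, so it has a partner $x\in X$ with $\varphi(x)\notin\{a,b\}$. In this case let $P$ be $P_x$ followed by $w$, which is a route by (R1).

In both cases $P$ ends at $w$, and no vertex of $P$ outside $T$ has color $a$ or $b$. It follows that $u$ and $v$ are not on $P$, and that every request of $a$ or $b$ on $P$ comes from an edge of $T$. By the definition of partners, $a$ is blocked neither at $w$ nor at $v$, and $b$ is not blocked at $u$. We also have $w\to u\to v\to u$. So Lemma~\ref{lem:route}(ii) shows that $w$ is adjacent to $v$.
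\end{proof}

\begin{proof}[End of the proof of Lemma~\ref{lem:ext}]
An \emph{arc} is a pair $(z,y)$ of vertices of $X\cup Y$ with $y\in N^+(z)$. It is \emph{one-way} if $z$ and $y$ are not partners. Let $A$ be the number of one-way arcs starting in $X$, and let $B$ be the number of one-way arcs from $Y$ to $X$.

A one-way arc ending at $y$ starts at a neighbor of $y$ outside $N^+(y)$. By Claim~\ref{clm:out}, there are at most $D+e(y)$ such neighbors. Therefore
\begin{equation}\label{eq:upper}
A+B\le D|X|+D|Y|+e(X)+e(Y).
\end{equation}

For $x\in X$ we have $N^+(x)\subseteq X\cup Y$, so at least $(\Delta-D)|X|-e(X)$ arcs start in $X$. By Claim~\ref{clm:clique}, at most $(\Delta-g)|X|$ of them end at a reliable partner. By definition, at most $2|Y|$ of them end at a partner that is not reliable. Thus
\begin{equation}\label{eq:A}
A\ge(g-D)|X|-2|Y|-e(X).
\end{equation}

By Claims~\ref{clm:out} and~\ref{clm:closed}, there are at least $(\Delta-D-2\theta-1)|Y|-e(Y)$ arcs from $Y$ to $X$. Each of them that is not one-way is the reverse of an arc from $X$ to $Y$, and there are at most $(\theta+1)|X|$ of those. So
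\[
B\ge(\Delta-D-2\theta-1)|Y|-(\theta+1)|X|-e(Y).
\]
We multiply this inequality by $\lambda=g/\Delta\le1$. We have $\lambda\theta=2\sqrt g$, and by~\eqref{eq:gap},
\[
\lambda(\Delta-D-2\theta-1)\ge g-D-4\sqrt g-1\ge D+2\sqrt g-1\ge D+2 .
\]
Since $B\ge\lambda B$, we obtain
\begin{equation}\label{eq:B}
B\ge(D+2)|Y|-(2\sqrt g+1)|X|-e(Y).
\end{equation}

When we substitute \eqref{eq:A} and~\eqref{eq:B} into~\eqref{eq:upper}, the terms in $|Y|$ cancel. Using~\eqref{eq:err}, we are left with
\[
(g-2D-2\sqrt g-1)\,|X|\le2e(X)+2e(Y)\le3\sqrt g\,|X| .
\]
As $X$ is non-empty, $g-2D\le5\sqrt g+1<6\sqrt g$. This contradicts~\eqref{eq:gap}.
\end{proof}

\section{Recoloring below the maximum degree}\label{sec:rec}

We first recall the example that limits the constants, and then prove Theorems~\ref{thm:chi}, \ref{thm:main} and~\ref{thm:small}.

\subsection{Frozen colorings}

The following construction is from~\cite{BHLN24}. Take $k$ disjoint pairs of vertices. Between any two pairs put three of the four possible edges, where the missing edge is chosen uniformly and independently. Give each pair its own color. Any two color classes induce a path, so every Kempe equivalent coloring has the same classes, and in particular uses all $k$ colors.

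With high probability the maximum degree is $\Delta=(\frac32+o(1))k$. The vertex set is the union of two sets, each inducing a binomial random graph with edge probability $3/4$, so with high probability the chromatic number is $O(k/\log k)$. Such a graph is not $k$-recolorable, although $k=(\frac23+o(1))\Delta$. Hence the constant $1/4$ in Theorems~\ref{thm:chi} and~\ref{thm:small} cannot be raised above $1/3$. The same is true for the second assertion of Theorem~\ref{thm:elim}.

\subsection{Overview of the proofs}

We fix a target coloring and install its classes one at a time. To install a class, we remove its color from the part of the graph that is not yet finished, and then give this color to the class. The finished classes are never touched again. The target must be chosen so that Theorem~\ref{thm:elim} keeps applying as the graph and the set of colors shrink.

\begin{lem}\label{lem:peel}
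Let $I_1,\dots,I_m$ be a partition of $V(G)$ into non-empty stable sets, with $m\le k$, and let $G_j=G-(I_1\cup\dots\cup I_j)$. Assume that for every $0\le j<m$, any prescribed color can be removed from any $(k-j)$-coloring of $G_j$ by Kempe changes. Then $G$ is $k$-recolorable.
\end{lem}

\begin{proof}
Let the colors be $1,\dots,k$, and start from any $k$-coloring. Suppose that for some $0\le j<m$, the class of color $i$ is exactly $I_i$ for all $i\le j$. Then $G_j$ is colored with $j+1,\dots,k$. Remove the color $j+1$ from $G_j$. By Observation~\ref{obs:lift}, this is done by Kempe changes in $G$. The color $j+1$ is now unused, so we can give it to the vertices of $I_{j+1}$ one at a time. By induction, every $k$-coloring is Kempe equivalent to the one in which each $I_i$ has color $i$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:chi}, \ref{thm:main} and~\ref{thm:small}}

\begin{proof}[Proof of Theorem~\ref{thm:chi}]
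Let $m=\chi(G)$, and note that $m\le k$. Among the colorings of $G$ with colors $1,\dots,m$, take one with the smallest sum of colors, and let $I_1,\dots,I_m$ be its classes. For $j<m$, each vertex of $G_j$ has a neighbor in each of $I_1,\dots,I_j$. So $G_j$ has maximum degree at most $\Delta-j$. Its clique number is at most $m-j\le(\Delta-j)+1-\gamma$. Since
\[
k-j-1\ge(\Delta-j)+1-s(\gamma),
\]
Theorem~\ref{thm:elim} applies to $G_j$ with $K=k-j-1$. The result follows from Lemma~\ref{lem:peel}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $t=\Delta+1-k$. By Theorem~\ref{thm:lm} we can assume that $t\ge1$. By Theorem~\ref{thm:elim}, we have $\chi(G)\le\Delta+1-\gamma$ for every integer $\gamma$ with $0\le\gamma\le s(g)$. By Theorem~\ref{thm:chi}, it is enough to find such an integer with $s(\gamma)\ge t+1$.

Assume first that $g\ge324t$. As $s$ is increasing on $[9,\infty)$, we have $s(g)\ge81t-27\sqrt t\ge54t$. Take $\gamma=54t$. Since $6\sqrt{54}<45$, we get $s(\gamma)\ge\frac94t\ge t+1$.

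Assume now that $t\le g/16-2\sqrt g$, so that $g>1024$. Take $\gamma=\lfloor s(g)\rfloor$. Then $\frac g4-\frac32\sqrt g-1\le\gamma\le\frac g4$, and
\[
s(\gamma)=\frac\gamma4-\frac32\sqrt\gamma\ge\frac g{16}-\frac98\sqrt g-\frac14\ge t+1 . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Let $\omega$ be the clique number of the graph $G$, and let $\xi=\frac{\omega+3}4+\frac32\sqrt\Delta$. Consider an induced subgraph of maximum degree at most $\Delta'\le\Delta$ and clique number $\omega'$. Taking $g=\Delta'+1-\omega'$, we see that
\begin{equation}\label{eq:simple}
\text{Theorem~\ref{thm:elim} applies to this subgraph for all integers }K\ge\tfrac34\Delta'+\xi .
\end{equation}

Let $p=\lceil\eta\Delta/4\rceil$ and $q=\lfloor\Delta/p\rfloor+1\le4/\eta+1$. Since $1\le\omega\le\delta\Delta$, we have $\Delta\ge1/\delta$, and $\xi/\Delta$ tends to $0$ with $\delta$. We choose $\delta$ so small that
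\begin{equation}\label{eq:delta}
\tfrac34p+(q+1)(\xi+1)\le\eta\Delta .
\end{equation}

By $q-1$ applications of Theorem~\ref{thm:lov}, there is a partition $V_1,\dots,V_q$ of $V(G)$ with the following properties. Each $G[V_i]$ has maximum degree at most $p-1$, and $G[V_{i+1}\cup\dots\cup V_q]$ has maximum degree at most $\Delta-ip$ for $0\le i<q$. By~\eqref{eq:simple}, each $V_i$ can be partitioned into at most $\frac34p+\xi+1$ stable sets. List all these stable sets as $I_1,\dots,I_m$, starting with those in $V_1$, then those in $V_2$, and so on.

Let $0\le j<m$, and let $i$ be such that $I_{j+1}\subseteq V_{i+1}$. Then $G_j$ has maximum degree at most $\Delta-ip$, and $j+1\le(i+1)(\frac34p+\xi+1)$. By~\eqref{eq:delta},
\[
k-j-1\ge\tfrac34(\Delta-ip)+\eta\Delta-\tfrac34p-q(\xi+1)\ge\tfrac34(\Delta-ip)+\xi .
\]
In particular $m\le k$. By~\eqref{eq:simple}, Theorem~\ref{thm:elim} applies to $G_j$ with $K=k-j-1$, and we conclude with Lemma~\ref{lem:peel}.
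\end{proof}

\subsection{Summary of the contributions}

Several ingredients come from earlier work. The alternative between repeated colors and a large clique is the one of~\cite{Ree98,MR14}, and a similar one appears in~\cite{BE19}. Shifting colors along a sequence of vertices goes back to Vizing's fans~\cite{Viz64}. Related moves appear in the work on cliques in graphs with $\chi=\Delta$ (see~\cite{CR15} and its references), and neighbors with a unique color are central in~\cite{KK08}. That the vertices which can replace a given vertex in a color class form a clique is also the key to the fractional version of Reed's conjecture~\cite{MR02}. The choice of $T$ resembles the constructions of trees with many leaves~\cite{KW91}, and installing one color class at a time was used for edge colorings in~\cite{Moh07}.

The new part is Lemma~\ref{lem:ext}. The route tree reduces all the interference between recolorings to the single error term~\eqref{eq:err}. As a result, the clique can be found by counting arcs in one fixed coloring, however large the graph is.

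\section{Concluding remarks}\label{sec:conc}

The proofs are effective. Removing one color takes at most $n(n+1)$ Kempe changes. So whenever one of our theorems applies with $k\le\Delta$, any two $k$-colorings are joined by $O(\Delta n^2)$ changes, each involving at most two vertices. Also, the only properties of $T$ that we used are~\eqref{eq:big} and the fact that adding one or two vertices does not increase $|\partial T|-\theta|T|$. Such a tree can be grown greedily. For $g\le\Delta$, this gives a deterministic polynomial-time algorithm that returns either a coloring with $\lceil\Delta+1-s(g)\rceil$ colors or a clique on more than $\Delta+1-g$ vertices. Unlike the algorithm of~\cite{BE19} it is not local, since routes can be long.

\medskip

The conjecture of~\cite{DLLPT25} that $\varepsilon=1/3$ remains open. Our constant $1/16$ is the product of two factors $1/4$. One comes from our bound on the chromatic number. If Reed's conjecture holds, then Theorem~\ref{thm:chi} gives $\varepsilon=1/8-o(1)$. The other comes from Lemma~\ref{lem:ext}, which only uses bichromatic components with one or two vertices. In the frozen example, the bichromatic components are paths on four vertices. It would be interesting to know whether components with three vertices can be used to raise $1/4$ to $1/3$ in Lemma~\ref{lem:ext}. This would make Theorems~\ref{thm:chi} and~\ref{thm:small} asymptotically best possible.

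\end{document}
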